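\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Coulomb gas in a Jordan domain]{Free energy of the Coulomb gas in a Jordan domain: the low temperature phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
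For a smooth Jordan domain $D$ of unit capacity, consider
$$
Z_n(D)=\frac1{n!}\int_{D^n}\prod_{1\le j<k\le n}|z_j-z_k|^\beta\prod_{j=1}^n d^2z_j .
$$
We prove that for every $\beta>4$,
$$
\lim_{n\to\infty}\log\frac{Z_n(D)}{Z_n(\D)}=\frac1{24}I^L+\frac{(\beta-4)^2}{16\beta}I^F,
$$
where $\D$ is the unit disc, and $I^L$ and $I^F$ are the Loewner and Fekete--Pommerenke energies of $\partial D$. The limit was previously known in the determinantal case $\beta=2$, where Johansson and Viklund showed that it equals $-I^L/12$. Our formula establishes, for smooth boundaries, the low temperature behaviour recently predicted by Li for polygons. We also prove a central limit theorem for all smooth linear statistics. The main step is to show that the particles form a double layer of constant strength along the wall.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $D\subset\C$ be a bounded Jordan domain with boundary $\Gamma$. The Coulomb gas confined to $D$ by a hard wall, at inverse temperature $\beta>0$, is the probability measure
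\begin{equation}\label{gas}
d\PP_n^D=\frac1{n!\,Z_n(D)}\prod_{1\le j<k\le n}|z_j-z_k|^\beta\prod_{j=1}^n\mathbf 1_D(z_j)\,d^2z_j .
\end{equation}
There is no neutralising background. The particles are therefore driven to the wall, and their empirical measure tends to the equilibrium measure $\sigma$ of $\overline D$. The influence of the shape of $D$ is measured by the scale invariant free energy
\begin{equation}
\mathcal F_n(D):=\log\frac{Z_n(D)}{Z_n(\D)}-\Big(\frac\beta2n(n-1)+2n\Big)\log\capa(\overline D).
\end{equation}

Two conformal functionals enter its description. Suppose that $\Gamma$ is $C^\infty$, and let $\phi(z)=\capa(\overline D)z+O(1)$ be the conformal map from $\{|z|>1\}$ onto the exterior of $\Gamma$. The Grunsky operator $B=(\sqrt{kl}\,a_{kl})_{k,l\ge1}$ is defined by
\begin{equation}\label{grunsky}
\log\frac{\phi(z)-\phi(w)}{z-w}=\log\capa(\overline D)-\sum_{k,l\ge1}a_{kl}z^{-k}w^{-l}.
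\end{equation}
It is symmetric, its entries decay rapidly, and $\|B\|<1$ \cite[Section 9.4]{Po75}. Write $f^\Gamma$ for the bounded harmonic extension of $f|_\Gamma$ to $\C\setminus\Gamma$, and set
$$
\cD(f,g):=\frac1\pi\int_{\C\setminus\Gamma}\nabla f^\Gamma\cdot\nabla g^\Gamma\,d^2z,\qquad \cD(f):=\cD(f,f),\qquad \psi:=\log|\phi'|\circ\phi^{-1}.
$$
The \emph{Loewner energy} \cite{TT06,Wa19} and the \emph{Fekete--Pommerenke energy} \cite{JV26} are
\begin{equation}
I^L(\Gamma)=-12\log\det(I-BB^*),\qquad I^F(\Gamma)=\cD(\psi).
\end{equation}
They appear in the following known results.

\begin{itemize}
\item \textbf{(Determinantal case)} For $\beta=2$, Johansson and Viklund \cite{JV26} proved that $\mathcal F_n(D)\to-I^L/12$, and they found the logarithmic divergence caused by corners. Their starting point is an exact determinantal formula.
\smallskip
\item \textbf{(Zero temperature)} For analytic $\Gamma$ of unit capacity, Pommerenke \cite{Po69} showed that the maximum of $\prod_{j<k}|z_j-z_k|^2$ is $n^ne^{I^F/8+o(1)}$; see \cite[Theorem 1.5]{JV26}.
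\smallskip
\item \textbf{(Gas on the curve)} If the particles are constrained to $\Gamma$ itself, the analogue of $\mathcal F_n$ tends to $\frac1{24}I^L+\frac{(\beta-2)^2}{16\beta}I^F$ for all $\beta>0$. This was predicted by Wiegmann and Zabrodin \cite{WZ22} and proved by Courteaut and Johansson \cite{CJ25}; see also \cite{CJV25,JW26}.
\end{itemize}

For the gas \eqref{gas}, we are not aware of a result in the literature on the limit of $\mathcal F_n(D)$ at any finite $\beta\ne2$. The depths of the particles cannot be ignored: at $\beta=2$ they turn $I^L/24$ into $-I^L/12$. Li \cite{Li26} recently studied the problem heuristically for polygons. For $\beta>4$, the prediction there is that a corner of interior angle $\pi\vartheta$ contributes $A_\beta(\vartheta)\log n$, where
\begin{equation}\label{Li}
A_\beta(\vartheta)=\frac1{12}\frac{(1-\vartheta)^2}{\vartheta}+\frac{(\beta-4)^2}{8\beta}\frac{(1-\vartheta)^2}{2-\vartheta}.
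\end{equation}
The derivation assumes that the charge fluctuations along the wall decouple from the depths. A conformal field theory ansatz gives a different coefficient \cite[Eq.~(17)]{Li26}, and the simulations in \cite{Li26} leave the limiting value unresolved. We determine the free energy of smooth domains in this whole range of temperatures.

\begin{thm}[\textbf{Free energy}]\label{Thm_free}
Let $\beta>4$, and let $D$ be a Jordan domain with $C^\infty$ boundary $\Gamma$. Then
\begin{equation}\label{main}
\lim_{n\to\infty}\mathcal F_n(D)=\frac1{24}I^L(\Gamma)+\frac{(\beta-4)^2}{16\beta}I^F(\Gamma).
\end{equation}
\end{thm}

To compare with \eqref{Li}, let $D$ be piecewise analytic with interior angles $\pi\vartheta_p$, where $\vartheta_p\in(0,2)\setminus\{1\}$. Let $D_r$ be the interior of the equipotential $\Gamma_r=\phi(\{|z|=r\})$. By \cite[Theorems 1.4 and 1.6]{JV26}, as $r\downarrow1$,
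$$
I^L(\Gamma_r)\sim2\sum_p\frac{(1-\vartheta_p)^2}{\vartheta_p}\log\frac1{r-1},\qquad
I^F(\Gamma_r)\sim2\sum_p\frac{(1-\vartheta_p)^2}{2-\vartheta_p}\log\frac1{r-1}.
$$
Substituting into \eqref{main} gives the following.

\begin{cor}\label{Cor}
For $\beta>4$,
$$
\lim_{r\downarrow1}\lim_{n\to\infty}\frac{\mathcal F_n(D_r)}{\log\frac1{r-1}}=\sum_pA_\beta(\vartheta_p).
$$
\end{cor}

\begin{rem}[Range of validity]
Multiplying \eqref{main} by $2/\beta$ and letting $\beta\to\infty$ gives Pommerenke's constant $I^F/8$. At $\beta=2$, on the other hand, the right-hand side of \eqref{main} has the wrong sign, so some restriction on $\beta$ is necessary. The threshold $4$ is the one predicted in \cite{Li26}; see also \cite{ST11} for the change in the density profile near this value. We do not treat $\beta\le4$. Nor do we prove the corner law for the polygon itself: in Corollary~\ref{Cor} the limit $n\to\infty$ is taken first.
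\end{rem}

Next we describe the fluctuations. Put $X:=\sum_j\delta_{z_j}-n\sigma$, and let $\partial_{\mathrm n}$ be the outward normal derivative.

\begin{thm}[\textbf{Central limit theorem}]\label{Thm_clt}
Let $\beta>4$. There is a constant $\delta_\beta\in(0,\infty)$ such that, for every $D$ as in Theorem~\ref{Thm_free} and every real $g\in C^\infty(\overline D)$, the variable $X(g)$ converges in law to a Gaussian with mean and variance
$$
\frac{4-\beta}{4\beta}\cD(\psi,g)-\delta_\beta\int_\Gamma\partial_{\mathrm n}g\,|dz|\qquad\text{and}\qquad\frac1{2\beta}\cD(g).
$$
\end{thm}

The constant $\delta_\beta$ is the mean depth of a particle, in units of the local spacing. Both theorems rest on the following law of large numbers in the disc.

\begin{thm}[\textbf{Uniform double layer}]\label{Thm_layer}
Let $\beta>4$ and $D=\D$. For every $f\in C(\overline\D)$,
$$
\sum_{j=1}^n(1-|z_j|)f(z_j)\longrightarrow\delta_\beta\int_0^{2\pi}f(e^{it})\,dt\qquad\text{in probability.}
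$$
\end{thm}

\subsection*{Strategy of the proofs}
The rotationally symmetric gas serves as the reference ensemble. A change of variables, as in \cite{Jo88,CJ25}, gives $Z_n(D)/Z_n(\D)=\E^\D_ne^F$, with $F$ quadratic in $X$. We then need the limit law of $X$ in the disc, and the uniform integrability of $e^F$.

The first step is to show that deep particles are rare (Lemma~\ref{Lem_depth}). This is where $\beta>4$ is needed. We prove a local law by taking moments in a loop equation, following Bourgade, Mody and Pain \cite{BMP22}. We then move a deep particle towards the wall, using a family of displacements of mean zero so that the first order errors cancel, in the manner of \cite{FP81}.

The second step is Theorem~\ref{Thm_layer}. The danger is that the boundary layer might have several phases with different mean depths. Now a particle at positive depth acts as a charge on the wall plus a dipole, and parallel dipoles repel by an inverse square law. If two samples had different mean depths, exchanging a block of $m$ particles between them would raise their joint density by a power of $m$, which is impossible. That dipolar repulsion prevents phase coexistence is an idea of Spivak and Kivelson \cite{SK04}, made rigorous for Ising models in \cite{BCK07}. Here the charge fluctuations cost at least as much as the dipoles gain, and we remove this cost by a transport adapted to the configuration outside the block (Lemma~\ref{Lem_factor}).

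The last step is to prove tightness of $X$ under $\PP_n^D$ (Lemma~\ref{Lem_tight}). What remains is a Gaussian integral.

\section{Proofs of main results}

Throughout, $\beta>4$, and by scaling $\capa(\overline D)=1$. We write $U^\mu(z)=\int\log|z-w|\,d\mu(w)$, so that $U^\sigma=0$ on $\overline D$. Let $\sd\in C^\infty(\overline D)$ be comparable to $\dist(\cdot,\Gamma)$, and let
$$
[X]_p:=\sup\{X(f):\|f\|_{C^p(\overline D)}\le1\}.
$$
Note that $\sum_j\sd(z_j)=X(\sd)\le C_p[X]_p$. Constants never depend on $n$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $O_P$, $o_P$ for bounds in probability.

We start with the change of variables.

\begin{lem}\label{Lem_change}
Let $p\ge1$ and $N\ge2p+2$. Let $T$ be a smooth orientation preserving diffeomorphism of $\C$ such that $\bar\partial T$ vanishes to order $N$ on $\Gamma$. Let $J_T$ be its Jacobian, and put $k(z,w)=\log|\frac{Tz-Tw}{z-w}|$ and $k(z,z)=\frac12\log J_T(z)$. Then, with $\mu=n\sigma+X$,
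\begin{equation}\label{change}
\Lambda_T:=\log\Big(\prod_{j<l}\Big|\frac{Tz_j-Tz_l}{z_j-z_l}\Big|^\beta\prod_jJ_T(z_j)\Big)=\frac\beta2\iint k\,d\mu\,d\mu+\Big(2-\frac\beta2\Big)\int k(z,z)\,d\mu .
\end{equation}
On $\overline D\times\overline D$ we have $k=k_0+O(\sd(z)^2\sd(w)^2)$ with $k_0\in C^{N-1}$. Moreover,
\begin{equation}\label{kbound}
\Big|\iint k\,dX\,dX\Big|\le C[X]_p^2,\qquad\Big|\int k(z,z)\,dX\Big|\le C[X]_p,
\end{equation}
where $C=O(\|T-\mathrm{id}\|_{C^{N+1}})$ when this norm is small.
\end{lem}

\begin{proof}
The identity \eqref{change} is immediate. Let $A_1$ and $A_2$ be the averages of $\partial T$ and $\bar\partial T$ over the segment $[z,w]$, so that $\frac{Tz-Tw}{z-w}=A_1+A_2\frac{\bar z-\bar w}{z-w}$. Let $\chi\in[0,1]$ be a smooth function of $|z-w|^2/(\sd(z)^2+\sd(w)^2)$ which vanishes near $0$ and equals $1$ beyond a small constant. Set
$$
k_0=\log\Big|A_1+\chi A_2\frac{\bar z-\bar w}{z-w}\Big|.
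$$
Where $\chi\ne1$, we have $\sd(z)\asymp\sd(w)$, and $|A_1|-|A_2|$ is bounded below. There $k-k_0=O(|A_2|)=O(\sd(z)^N)$. The function $A_2$ vanishes to order $N$ on $\{z=w\in\Gamma\}$, and each derivative of $\chi\frac{\bar z-\bar w}{z-w}$ loses one power of the distance to this set. Hence $k_0\in C^{N-1}$, and \eqref{kbound} follows. For $T$ near the identity, all these bounds are linear in the norms of $A_1-1$ and $A_2$.
\end{proof}

Extend $\phi$ to a smooth diffeomorphism of $\C$, and apply the lemma in the disc with $T=\phi$ and arbitrary $N$. Since $\phi$ maps one equilibrium measure to the other, $\int k(z,w)\,d\sigma(w)=0$ for $z\in\overline\D$. Also $\int\log|\phi'|\,d\sigma=0$. Therefore
\begin{equation}\label{reduction}
\mathcal R_n:=\frac{Z_n(D)}{Z_n(\D)}=\E_n^\D e^F,\qquad F=\frac\beta2\iint k\,dX\,dX+\Big(2-\frac\beta2\Big)\int k(z,z)\,dX,
\end{equation}
and $|F|\le C_p(1+[X]_p^2)$ for every $p$. If we identify $\D$ with $D$ by $\phi$, then $\PP_n^D=\mathcal R_n^{-1}e^F\,\PP_n^\D$, and the norms $[X]_p$ in the two domains are equivalent.

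We also record the effect of adding a particle. Let $G\ge0$ be the Green function of $D$, with singularity $-\log|z-w|$. For $n-1$ particles put
$$
P(a)=\prod_k(a-z_k),\qquad W_a=|P(a)|^\beta e^{\beta\sum_kG(a,z_k)}.
$$
Thus $\log W_a$ is the harmonic extension of $\beta\log|P|$ from $\Gamma$ to $D$. Let $G_j=\sum_{k\ne j}G(z_j,z_k)\ge0$. By \eqref{gas}, for $f\ge0$,
\begin{equation}\label{insert}
\E_n\sum_jf\big(z_j;(z_k)_{k\ne j}\big)e^{\beta G_j}=\frac{Z_{n-1}}{Z_n}\int_D\E_{n-1}[f(a;\cdot)W_a]\,d^2a,\qquad n=\frac{Z_{n-1}}{Z_n}\int_D\E_{n-1}|P(a)|^\beta d^2a .
\end{equation}

\medskip

\emph{From here to the end of the proof of Theorem~\ref{Thm_layer}, we take $D=\D$.} Up to Lemma~\ref{Lem_depth} we also allow $d^2z$ to be multiplied by a radial weight with values in $[1,e]$. The constants will not depend on this weight.

By rotational invariance and subharmonicity, $\E W_a\le\E|P(1)|^\beta$ and $\E|P(a)|^\beta\ge|a|^{\beta(n-1)}\E|P(1)|^\beta$ for $|a|\le1$. The second identity in \eqref{insert} thus gives
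\begin{equation}\label{contact}
\frac{Z_{n-1}}{Z_n}\sup_a\E_{n-1}W_a\le Cn^2 .
\end{equation}
Write $z_j=e^{2\pi i\zeta_j/n}$, with $\zeta_j=x_j+iy_j$, $x_j\in\R/n\Z$ and $y_j>0$. On $\R/n\Z$, the symbol $|x|$ means the distance to $0$. Apart from the radial weight, the density is proportional to
\begin{equation}\label{cyl}
\prod_{j<k}\Big|\sin\frac{\pi(\zeta_j-\zeta_k)}n\Big|^\beta\prod_je^{-\lambda_ny_j},\qquad\lambda_n=\frac{\pi(\beta(n-1)+4)}n .
\end{equation}
Let $s_*$ be the power of $2$ in $(n/16,n/8]$, and put $\hat y=\min(y,s_*)$. For $s\in2^\Z$ with $s\le s_*$, let $N_s$ be the number of particles in the box
$$
\mathsf B_s=\{0\le x<s,\ s\le\hat y<2s\}.
$$
In $\D$, this box has area $O(s^2/n^2)$, and $G\ge c$ on $\mathsf B_s\times\mathsf B_s$. So \eqref{insert} and \eqref{contact} give $\E N_se^{cN_s}\le Cs^2$, and hence
\begin{equation}\label{crude}
\E N_s^q\le C_qs^2,\qquad\|N_s\|_q\le C_q\log(2+s).
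\end{equation}
Let $h$ be the right continuous $n$-periodic function with $h(0)=0$ and $dh=\sum_j\delta_{x_j}-dx$. For $\im\alpha>0$, put
$$
S(\alpha)=\sum_jc_j,\qquad c_j=\frac\pi n\cot\frac{\pi(x_j-\alpha)}n .
$$

\begin{lem}\label{Lem_local}
For even $q$ and $1\le r\le n$,
\begin{equation}\label{local}
\|S(t+ir)-i\pi\|_q\le C_q\frac{b(r)}r,\qquad b(r):=1+\sum_{1\le s\le s_*}\|N_s\|_{2q}\min\Big(1,\frac rs\Big)^{1/(4q)},
\end{equation}
where the sum is over dyadic $s$. Moreover, $\|h(x)\|_q\le C_q\log^3(2+|x|)$.
\end{lem}

\begin{proof}
We may take $t=0$. Put $p(x)=(r+|x|)^{-1}$, $p_j=p(x_j)$ and $\kappa_{jk}=c_jc_k+\pi^2/n^2=O(p_jp_k)$. Then
$$
Q:=S^2+\pi^2=\sum_{j,k}\kappa_{jk},\qquad\partial_{x_j}c_j=-\kappa_{jj},\qquad(c_j-c_k)\frac\pi n\cot\frac{\pi(x_j-x_k)}n=-\kappa_{jk}.
$$
Integrating $\sum_j\partial_{x_j}(c_jf)$ by parts against \eqref{cyl}, we obtain
\begin{equation}\label{loop}
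\E[f(Q-R)]=\frac2\beta\E\sum_jc_j\partial_{x_j}f,\qquad R=\Big(1-\frac2\beta\Big)\sum_j\kappa_{jj}+\sum_{j\ne k}\frac{\sinh^2\frac{\pi(y_j-y_k)}n}{|\sin\frac{\pi(\zeta_j-\zeta_k)}n|^2}\kappa_{jk}.
\end{equation}
Assigning each pair to its deeper member gives
$$
|R|\le C\sum_{j,k}p_jp_k\frac{\hat y_j^2}{\hat y_j^2+|x_j-x_k|^2}.
$$
Let $M=\|\#\{j:0\le x_j<1\}\|_{2q}\in[1,n]$. We claim that $\|R\|_q\le CMb(r)/r$.

Consider first the terms with $y_j<1$. For a unit interval $I$ and $s<1$, split $I\times[s,2s)$ into $1/s$ boxes and take the largest particle count. Let $\Xi_I$ be the sum of these maxima over $s$. By \eqref{crude}, $\|\Xi_I\|_{2q}\le C\sum_{s<1}s^{1/(2q)}\le C$. For every $x$,
$$
\sum_{x_j\in I,\,y_j<1}\frac{y_j^2}{y_j^2+|x_j-x|^2}\le\frac{C\,\Xi_I}{1+\dist(x,I)^2}.
$$
By the H\"older and Minkowski inequalities, these terms have norm at most $CM\int p^2\le CM/r$.

Next consider the terms with $s\le\hat y_j<2s$, where $s\ge1$. With $d=r+|x|$, summation over unit intervals gives
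$$
\Big\|\sum_kp_k\frac{s^2}{s^2+|x-x_k|^2}\Big\|_{2q}\le CM\frac s{s+d}\log\Big(2+\frac sr\Big).
$$
Cut the circle into arcs $J$ of length $|J|\le s$ comparable to $\min(s,d)$. On each arc, this sum and $p$ vary by bounded factors. By stationarity and superadditivity of $N\mapsto N^{2q}$, the number of particles of the layer over $J$ has $L^{2q}$ norm at most $C(|J|/s)^{1/(2q)}\|N_s\|_{2q}$. Summing over $J$, the layer contributes at most
$$
\frac{CM}r\|N_s\|_{2q}\min\Big(1,\frac rs\Big)^{1/(2q)}\log\Big(2+\frac sr\Big).
$$
This proves the claim.

Now take $f=\bar Q|Q|^{q-2}$ in \eqref{loop}. Since $|\partial_{x_j}Q|\le C|S|p_j^2$ and $\|\sum_jp_j^3\|_q\le CM/r^2$, we get
$$
\|Q\|_q\le\frac Cr\Big(Mb(r)+(M\|S\|_{2q})^{1/2}\Big),\qquad\|S\|_{2q}\le\pi+\|Q\|_q^{1/2}.
$$
By \eqref{crude}, $b(r)\le C\log^2(2+r)$. For $r=1$ we have $M\le C\|\im S\|_{2q}$, so these inequalities force $M\le C$. It follows that $\|Q\|_q\le Cb(r)/r$ for all $r$. As $\im S>0$, we have $|S-i\pi|\le|Q|/\pi$, which gives \eqref{local}.

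For $1\le x\le n/2$, the bound $M\le C$ shows that $h(x)$ differs from its Poisson smoothing $\frac1\pi\im\int_0^x(S(t+i)-i\pi)\,dt$ by $O(\log(2+x))$ in $L^q$. Move the contour up to height $x$ and apply \eqref{local}. The remaining values of $x$ follow from stationarity and $M\le C$.
\end{proof}

We can now show that deep particles are rare.

\begin{lem}\label{Lem_depth}
There is $\varepsilon=\varepsilon(\beta)>0$ such that, for $1\le s\le s_*$ and all $x$,
\begin{equation}\label{depth}
\E N_s^q\le C_qs^{-\varepsilon},\qquad\E h(x)^2\le C\log(2+|x|).
\end{equation}
For the unweighted gas and $0<\eta<1$, we also have
\begin{equation}\label{depth2}
\frac{Z_{n-1}(\D)}{Z_n(\D)}\le Cn^{-\varepsilon},\qquad\PP_n^\D\Big(\sum_j\min(1-|z_j|,\eta)>C\Big)\le e^{-1/\eta}.
\end{equation}
\end{lem}

\begin{proof}
Since $\beta>4$, we can fix $\tau\in(0,1)$ with $\frac\beta2(1-\tau)>2$. Let $r\le s_*$ be large and dyadic, and put $s=r^\tau$. For $a\in\D$ define
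$$
L_a(\zeta)=\log|1-\bar ae^{2\pi i\zeta/n}|,\qquad g_a(x)=-\frac1\pi\arg(1-\bar ae^{2\pi ix/n}),\qquad\ell_a=-\log(1-|a|^2).
$$
Both $L_a$ and $g_a$ are harmonic in $a$, and $\log W_a=\beta\sum_kL_a(\zeta_k)$. Put
$$
\mathsf A_a=\sum_kg_a(x_k)\partial_xL_a(\zeta_k),\qquad\mathsf Q_a=\sum_{j<k}\bigg(\frac{g_a(x_j)-g_a(x_k)}{\frac n\pi\sin\frac{\pi(x_j-x_k)}n}\bigg)^2 .
$$
A Fourier expansion shows that both expressions equal $\ell_a$ if the particles are replaced by the measure $dx$ on the wall.

To bound the deviations from $\ell_a$, let $1\le\rho\le n$ and $p(x)=(\rho+|x-t|)^{-1}$, and set
$$
\mathsf E_\rho(t)=\int_{\R/n\Z}p^2\big(1+|h(x)-h(t)|\big)^2dx+\sum_kp(x_k)\min\big(1,\hat y_kp(x_k)\big).
$$
Suppose that $a$ has depth $y\ge\rho$ and abscissa within $\rho$ of $t$. Then
\begin{equation}\label{dev}
|\mathsf A_a-\ell_a|+|\mathsf Q_a-\ell_a|+\sum_kp(x_k)^2\le C\,\mathsf E_\rho(t).
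\end{equation}
Indeed, $|g_a|\le1/2$, and the derivatives of order $l\ge1$ of $g_a$ and $L_a$ are $O(p^l)$. The sum in $\mathsf E_\rho$ therefore bounds the effect of setting all $y_k=0$ in $\mathsf A_a$. The kernel of $\mathsf Q_a$ is $O(\min(p(x),p(x'))^2)$, and a derivative in $x$ or $x'$ costs a factor $p(x)$ or $p(x')$. Integration by parts against $dh$ gives \eqref{dev}. The bound still holds if one particle is omitted on the left. By Lemma~\ref{Lem_local} and \eqref{crude},
\begin{equation}\label{devmean}
\E\,\mathsf E_\rho(t)\le C\int p^2\log^6(2/p)\,dx\le C\rho^{-1/2}.
\end{equation}

Let $a\in\mathsf B_r$, and let $\omega_a$ be the harmonic measure of the circle $\{y=s\}$ seen from $a$. For $b$ on this circle, move $n-1$ particles by the map
$$
T_b:\ x_k\mapsto x_k+g_b(x_k)-g_a(x_k),
$$
keeping their depths. The displacement has derivative $O(1/s)$, and its $\omega_a$-mean is zero. Let $\varpi$ be the density of $\PP_{n-1}$. Expand the logarithm of $(W_b\varpi)\circ T_b\cdot\operatorname{Jac}(T_b)/\varpi$ to second order, using
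$$
\Big|\partial_x^2\log\Big|\sin\frac{\pi\zeta}n\Big|\Big|\le\Big(\frac n\pi\sin\frac{\pi x}n\Big)^{-2},
$$
and average over $b$. The first order terms from $\varpi$ and from the Jacobian cancel. Writing $t_b$ for the abscissa of $b$, the average is at least
$$
\log W_a+\beta\Big(\int\mathsf A_b\,d\omega_a-\mathsf A_a\Big)-\frac\beta2\Big(1+\frac Cs\Big)\Big(\int\mathsf Q_b\,d\omega_a-\mathsf Q_a\Big)-C\int\sum_k\frac{d\omega_a(b)}{(s+|x_k-t_b|)^2}.
$$
Denote this expression by $\log W_a+\frac\beta2\log(r/s)-\mathcal E_a$. A change of variables and Jensen's inequality give
\begin{equation}\label{jensen}
(r/s)^{\beta/2}\,\E_{n-1}[W_ae^{-\mathcal E_a}]\le\sup_b\E_{n-1}W_b .
\end{equation}

Now $\ell_b-\ell_a\ge\log(r/s)-C$. By Harnack's inequality, $\omega_a\le C\omega_{a_0}$ for a fixed $a_0\in\mathsf B_r$. So if $\mathcal E_a$ is evaluated on an $n$-particle configuration with any one particle removed, \eqref{dev} gives
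$$
\sup_{a\in\mathsf B_r}\mathcal E_a\le C+C\,\mathsf E_r(0)+C\int\mathsf E_s(t_b)\,d\omega_{a_0}(b).
$$
By \eqref{devmean}, the right-hand side is at most $C+1$ outside an event of probability $O(s^{-1/2})$. Apply \eqref{insert} with $f=\mathbf 1_{\mathsf B_r}(a)e^{-\mathcal E_a}$, and use \eqref{contact} and \eqref{jensen}. This yields
$$
\PP(N_r\ge1)\le Cr^2(s/r)^{\beta/2}+Cs^{-1/2},
$$
which is a negative power of $r$. Together with \eqref{crude} and the Cauchy--Schwarz inequality, this proves the first bound in \eqref{depth}.

Consequently $b(r)\le C$ in \eqref{local}. Let $\mathsf s_l=\E|\sum_je^{2\pi ilx_j/n}|^2$. By \eqref{local} and Parseval's identity, $\sum_{1\le l\le L}\mathsf s_l\le CL^2$ for $L\le n$. Also $\sum_{l>n}\mathsf s_l/l^2\le C\int_0^1\E h(x)^2dx\le C$. The second bound in \eqref{depth} now follows from
$$
\E h(x)^2=\frac2{\pi^2}\sum_{l\ge1}\frac{\mathsf s_l}{l^2}\sin^2\frac{\pi lx}n .
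$$

Next take $r=s_*$ and $a=0$ in \eqref{jensen}, where $W_0=1$. The bounds \eqref{dev} and \eqref{devmean} apply to $\PP_{n-1}$ too, since using the scale $n$ in place of $n-1$ changes the counting discrepancy by at most $1$. Hence $\E_{n-1}e^{-\mathcal E_0}\ge c$, and \eqref{contact} gives the first bound in \eqref{depth2}.

Finally, \eqref{depth} gives $\E\sum_j(1-|z_j|)\le C$ for all admissible weights. Use the weights $\exp(t\min(1-|z|,\eta)/\eta)$ and integrate over $0\le t\le1$. We obtain $\log\E_n^\D\exp(\eta^{-1}\sum_j\min(1-|z_j|,\eta))\le C/\eta$, and Markov's inequality completes the proof.
\end{proof}

We turn to Theorem~\ref{Thm_layer}, and drop the radial weight. Extend the configuration periodically to the upper half-plane. Label it by $\Z$ in order of increasing abscissa, giving the label $0$ to a uniformly chosen particle. The resulting Palm law $\PP^0$ of $(\zeta_k-x_0)_{k\in\Z}$ is invariant under shifts of the labels. Put
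$$
u_k=x_k-x_0-k,\qquad Y_0=0,\quad Y_k-Y_{k-1}=\hat y_k,\qquad\alpha_i=\min_{a\in\R}4^{-i}\sum_{|k|\le2^{i+2}}|Y_k-ak|.
$$
Fix $\gamma\in(0,1/20)$ with $(1-10\gamma)(1+\varepsilon)>1$. Below, $m$ is a power of $2$.

\begin{lem}\label{Lem_regular}
Every sequence $n\to\infty$ has a subsequence along which the following hold under $\PP^0$. The limit in $n$ is always taken first.
\begin{itemize}
\item[(i)] With probability tending to one as $K\to\infty$, we have $|x_{\pm1}-x_0|\ge1/K$ and, for all $k$,
$$
|u_k|\le K|k|^\gamma,\qquad y_k=\hat y_k\le K(1+|k|)^{1-10\gamma},\qquad|Y_k|\le K|k|^{1+\gamma}.
$$
\item[(ii)] As $m\to\infty$, $u_m=O_P(\sqrt{\log m})$ and $\sum_{0<|k|\le m^4}u_k^2/|k|=O_P(\log^2m)$.
\item[(iii)] As $m\to\infty$, $\sum_{0<|k|\le m^4}(Y_k/k-Y_l/l)^2/|k|=o_P(\log m)$ for $l=\pm m$.
\item[(iv)] As $i_0\to\infty$, $\sum_{i_0\le i\le\log_2m}\alpha_i^2\to0$ in probability, uniformly in $m$.
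\end{itemize}
\end{lem}

\begin{proof}
The $\PP^0$-probability of an event is the expected number of particles with $x_j\in[0,1)$ from which it is seen. The number of particles over $[0,1)$ is bounded in $L^2$. By the Cauchy--Schwarz inequality, it is enough to prove the assertions under the stationary law, simultaneously for all choices of $x_0\in[0,1)$. Note also that \eqref{crude} and \eqref{depth} give
\begin{equation}\label{tail}
\PP^0(y_0<s)\le Cs,\qquad\PP^0(\hat y_0\ge s)\le Cs^{-1-\varepsilon}.
\end{equation}

We begin with the gaps. Given the other particles, $z_j$ has a subharmonic density. So for fixed $s<1$, the conditional density of $\zeta_j$ on $[0,1)\times[s,1/s]$ is at most $C_s$ times the conditional probability that $x_j\in[-1,2]$. The expected number of particles in this rectangle whose abscissa is within $1/K$ of another one is therefore at most $C_sK^{-1}\E(\#\{j:x_j\in[-1,2]\})^2=O_s(1/K)$. With \eqref{tail}, this proves the gap condition.

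Next, spread out the depths by setting
$$
\rho(x)=\sum_{j\in\Z}\frac{\hat y_j}{2(1+\hat y_j)}\mathbf 1_{\{|x-x_j|\le1+\hat y_j\}},\qquad\theta_k=\frac1k\int_0^k\rho(x)\,dx .
$$
The process $\rho$ is stationary, and $\|\rho(0)\|_2\le C+C\sum_{s\ge1}\|N_s\|_2\le C$. With probability tending to one as $K\to\infty$, for all $x$, $j$ and $d\ge1$,
\begin{equation}\label{good}
|h(x)|\le K(1+|x|)^\gamma,\qquad\hat y_j\le K(1+|x_j|)^{1-10\gamma},\qquad\int_{-d}^d\rho^2\le Kd^{1+\gamma}.
\end{equation}
For the first bound, use the moments of $h$ at integer points and the monotonicity of $h(x)+x$. For the other two, use \eqref{tail} and Markov's inequality on dyadic scales.

Assume \eqref{good}. Since $u_k=h(x_0)-h(x_k)$, we have $|u_k|\le C_K|k|^\gamma$. Only mass within $C_K|k|^{1-10\gamma}$ of $\{0,k\}$ can be counted differently in $Y_k$ and in $k\theta_k$. Hence, by the Cauchy--Schwarz inequality,
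\begin{equation}\label{Ytheta}
|Y_k/k-\theta_k|\le C_K|k|^{-4\gamma}.
\end{equation}
This gives (i), after enlarging $K$.

The first bound in \eqref{good}, recentred at $m$, gives $|u_m|\le|h(m)|+C_K(1+|u_m|)^\gamma$. So $u_m=O_P(\sqrt{\log m})$ by \eqref{depth}. Since $h$ has slope $-1$ and unit jumps,
$$
\sum_{0<x_k\le d}h(x_k)^2\le C\int_0^d(1+h^2)\,dx+C(1+|h(d)|^3).
$$
For $d\ge2$ the right-hand side has mean $O(d\log d)$. Summing over dyadic $d$, on both sides of the origin, proves (ii).

Finally, write $\E\rho(0)\rho(x)=\int e^{i\xi x}\,d\mathsf m_n(\xi)$. Choose the subsequence so that $\mathsf m_n$ converges vaguely to a finite measure $\mathsf m$. With $\varphi(t)=(e^{it}-1)/(it)$,
$$
\lim_n\E(\theta_k-\theta_l)^2=\int|\varphi(k\xi)-\varphi(l\xi)|^2\,d\mathsf m(\xi).
$$
This is bounded and tends to $0$ as $|k|,|l|\to\infty$, so (iii) follows from \eqref{Ytheta}. The same formula bounds the limiting second moment of $4^{-i}\sum_{|k|\le2^{i+2}}|k||\theta_k-\theta_{2^i}|$ by
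$$
C\int\min\big(2^i|\xi|,(2^i|\xi|)^{-1}\big)^2d\mathsf m(\xi).
$$
This is summable in $i$, and (iv) follows from \eqref{Ytheta}.
\end{proof}

We now construct the transport. Take $x_0=0$. Call a configuration \emph{$K$-regular} if the bounds in (i) hold as seen from both labels $0$ and $m$. Let
$$
A=\{1,\dots,m-1\},\qquad E=\{k:|k|\le m^3\}\setminus A,\qquad d_x=1+\dist(x,\{0,m\}).
$$
The \emph{exterior} $\eta$ of the configuration consists of the particles whose labels are not in $A$ modulo $n$. For $t\notin(0,m)$, let $u(t)=u_k$, where $k\in E$ is nearest to $t$. For $0<x<m$, put
\begin{equation}\label{riesz}
u(x)=\int_{\R\setminus[0,m]}\mathsf P(x,t)u(t)\,dt,\qquad\mathsf P(x,t)=\frac1{\pi|t-x|}\sqrt{\frac{x(m-x)}{t(t-m)}} .
\end{equation}
This is M.~Riesz's Poisson kernel for the half-Laplacian \cite{La72}. It has total mass one, and
\begin{equation}\label{harm}
\mathrm{p.v.}\!\int_\R\frac{u(x)-u(t)}{(x-t)^2}\,dt=0\qquad(0<x<m).
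\end{equation}
Let $\chi$ be a smooth step function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define $v=\chi(x/L)u$ on $[0,m/2]$, $v=u_m+\chi((m-x)/L)(u-u_m)$ on $[m/2,m]$, and $v=u$ elsewhere.

For $1\le x\le2m/3$ we have $|\partial_x^l\mathsf P|\le C_lx^{-l}\mathsf P$, and symmetrically at the other end. So for a $K$-regular configuration and $0<x<m$,
\begin{equation}\label{vbound}
|v(x)-u_e|\le C_Kd_x^\gamma,\qquad|v^{(l)}(x)|\le C_Kd_x^{\gamma-l}\quad(l=1,2,3),
\end{equation}
uniformly in $L\ge1$, where $e\in\{0,m\}$ is the nearer end. Choose $L=L(K)$ so that $|v'|\le1/10$ on $(0,m)$. Then
$$
T_\eta(x+iy)=x+v(x)+iy(1+v'(x))
$$
maps $(0,m)\times\R_+$ onto $(0,x_m)\times\R_+$ and preserves the order of abscissae. We call $\tilde\zeta=(T_\eta^{-1}\zeta_j)_{j\in A}$ the \emph{normalised interior}. Let $\varpi_n(\eta,\tilde\zeta)$ be the density of $\PP^0$ in these coordinates.

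\begin{lem}\label{Lem_factor}
Let $m\ge m_0(K)$ and $n\ge n_0(K,m)$. There are functions $\mathsf a_n$ and $\mathsf b$, the latter independent of $n$, with the following property. Let $\eta$ be the exterior of a $K$-regular configuration, and let $\tilde\zeta$ be the normalised interior of a possibly different one. Then
$$
\log\varpi_n(\eta,\tilde\zeta)=\mathsf a_n(\eta)+\mathsf b(\tilde\zeta)-\beta\sum_{j\in A,\,k\in E}\frac{\tilde y_jy_k}{(j-k)^2}-\pi\beta\sum_{j\in A}\tilde y_j\nabla v(j)+O_K(1),
$$
where $\nabla v(j)=v(j+1)-v(j)$, and the error is uniform in $m$.
\end{lem}

This is a deterministic computation, which we carry out in Appendix~\ref{App}.

\begin{proof}[Proof of Theorem~\ref{Thm_layer}]
Take two subsequences $n$ and $n^\dagger$ as in Lemma~\ref{Lem_regular}, and independent samples from the two Palm laws. Quantities of the second sample carry a dagger. Put $\theta=Y_m/m$. We claim that $\theta-\theta^\dagger\to0$ in probability, as $n,n^\dagger\to\infty$ and then $m\to\infty$.

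Let $\mathcal G$ be the event that both samples are $K$-regular. On $\mathcal G$, define
$$
\Lambda=\log\frac{\varpi_n(\eta,\tilde\zeta^\dagger)\,\varpi_{n^\dagger}(\eta^\dagger,\tilde\zeta)}{\varpi_n(\eta,\tilde\zeta)\,\varpi_{n^\dagger}(\eta^\dagger,\tilde\zeta^\dagger)}.
$$
Exchanging $\tilde\zeta$ and $\tilde\zeta^\dagger$ preserves Lebesgue measure, so
\begin{equation}\label{swap}
\E[e^\Lambda\mathbf 1_{\mathcal G}]\le1 .
\end{equation}
Apply Lemma~\ref{Lem_factor} to all four factors. Since $\tilde y_j=y_j(1+O_K(d_j^{\gamma-1}))$, replacing $\tilde y_j$ by $y_j$ costs $O_K(\sum_jy_jd_j^{2\gamma-2})=O_K(1)$. With $\Delta_j=y_j-y_j^\dagger$, we obtain
\begin{equation}\label{Lambda}
\Lambda=\beta\sum_{j\in A,\,k\in E}\frac{\Delta_j\Delta_k}{(j-k)^2}+\pi\beta\sum_{j\in A}\Delta_j\nabla(v-v^\dagger)(j)+O_K(1).
\end{equation}

Consider the first sum. For a finitely supported sequence $(a_j)_{j\ge1}$, put $|a|_*^2=\sum_jj^{-3}(a_1+\dots+a_j)^2$. Two summations by parts and Schur's test give
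$$
\Big|\sum_{j,k\ge1}\frac{a_jb_k}{(j+k-1)^2}\Big|\le C|a|_*|b|_* .
$$
Restrict $\Delta_j$ to $A$, or to one half of $E$, and read it outwards from $0$ or $m$. Write it as the constant $\theta-\theta^\dagger$ plus a remainder. The constant part has norm $O_P(\sqrt{\log m})$, and by (iii) the remainder has norm $o_P(\sqrt{\log m})$. Since $\sum_{j\in A,k\in E}(j-k)^{-2}=2\log m+O(1)$, the first sum equals
$$
2(\theta-\theta^\dagger)^2\log m+o_P(\log m).
$$

We show that the second sum is $o_P(\log m)$. It suffices to treat $\sum_jy_j\nabla v(j)$, where $y$ and $v$ may come from either sample. Write $v=u_m\chi(3x/m)+\bar v$. The first part contributes $O(|u_m|\theta)=O_P(\sqrt{\log m})$. Let $V_i$ be the maximum of $2^{il}|\bar v^{(l)}(x)|$ over $0\le l\le2$ and $2^{i-1}\le d_x\le2^{i+1}$. The sum of $\mathsf P(x,t)$ over dyadic $x\le2m/3$ is at most $C\min(|t|^{-1},mt^{-2})$ for $t<0$, and at most $Cmt^{-3/2}(t-m)^{-1/2}$ for $t>m$. So the Cauchy--Schwarz inequality in \eqref{riesz}, used at both ends, and (ii) give
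$$
\sum_iV_i^2\le C_K+C\Big(u_m^2+\sum_{k\in E,\,k<0}\frac{u_k^2}{|k|}+\sum_{k\in E,\,k>m}\frac{(u_k-u_m)^2}{k-m}\Big)=O_P(\log^2m).
$$
Split $\bar v$ by a smooth dyadic partition of unity at each end. The discrete gradient of each piece has sum zero. After a summation by parts, the piece at scale $2^i$ therefore contributes at most $CV_i\alpha_i$, with $\alpha_i$ seen from the relevant end. The scales $i<i_0$ contribute $O_{K,i_0}(1)$. The others contribute at most $O_P(\log m)(\sum_{i\ge i_0}\alpha_i^2)^{1/2}$, and (iv) gives the assertion.

Thus $\Lambda=2\beta(\theta-\theta^\dagger)^2\log m+o_P(\log m)$ on $\mathcal G$. By \eqref{swap}, $\PP(\mathcal G\cap\{\Lambda>t\log m\})\le m^{-t}$ for every $t>0$. Letting $K\to\infty$ proves the claim.

By \eqref{tail}, $\theta$ is uniformly integrable, and $\delta_n:=\E^0\hat y_0=\E^0\theta$ is bounded away from $0$ and $\infty$. The claim and independence give
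$$
\E|\theta-\delta_{n^\dagger}|\le\E|\theta-\theta^\dagger|\longrightarrow0 .
$$
Hence all subsequential limits of $\delta_n$ coincide. Call this limit $\delta_\beta$. Cutting the labels into blocks of length $m$, we get $Y_{\lfloor tn\rfloor}/n\to t\delta_\beta$ in $L^1$ for each $t\in[0,1]$. By (i), $x_k=k+o(n)$ and $1-|z_k|=(1+o(1))2\pi y_k/n$, uniformly in $k$ and with high probability. So $\sum_k(1-|z_k|)\delta_{z_k}$ converges weakly in probability to $\delta_\beta$ times arc length. The limit is rotation invariant, so the choice $x_0=0$ is immaterial.
\end{proof}

We return to a general domain $D$. Put $\mathsf M(g)=\frac{4-\beta}{4\beta}\cD(\psi,g)$.

\begin{lem}\label{Lem_ward}
For every $p\ge1$ there is $p'\ge p$ with the following property. Let $g\in C^\infty(\overline D)$ be harmonic in $D$, with $H:=1+\|g\|_{C^{p'}}\le n^{1/4}$. Then there is a diffeomorphism $T$ of $\overline D$ with $\|T-\mathrm{id}\|_{C^{p+1}}=O(H/n)$ and
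\begin{equation}\label{ward}
\Lambda_T=-X(g)+\mathsf M(g)-\frac{\cD(g)}{4\beta}+O\Big(\frac{H^3(1+[X]_p^2)}n\Big).
\end{equation}
Moreover, $\E[e^{\Lambda_T}\mathbf 1_{\mathcal G}]=\PP(T\mathcal G)$ for every event $\mathcal G$.
\end{lem}

\begin{proof}
Let $\nu=\frac1{2\pi}\nabla^2g^\Gamma$. This is a smooth measure on $\Gamma$ of total mass zero. It satisfies $U^\nu=g+\mathrm{const}$ on $\overline D$, and $\int f\,d\nu=-\frac12\cD(f,g)$. Integrating $\nu$ along $\Gamma$, we find a tangent vector field $V$ such that, for all smooth $f$,
$$
\int V\cdot\nabla f\,d\sigma=-\frac1\beta\int f\,d\nu=\frac{\cD(f,g)}{2\beta}.
$$
Extend $V$ to a compactly supported field with $\bar\partial V$ vanishing to order $2p+2$ on $\Gamma$. If $p'$ is large, all the norms of $V$ that we use are $O(H)$. Let $T$ be the flow of $V$ at time $1/n$. It preserves $\overline D$. By the linearised flow equation, $\bar\partial T$ vanishes to the same order as $\bar\partial V$. Also $n(T_*\sigma-\sigma)=-\nu/\beta+O(H^2/n)$ in $C^{p+2}(\Gamma)$.

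Expand $\mu=n\sigma+X$ in \eqref{change}. The two terms in \eqref{kbound} go into the error. Since $U^\sigma=0$ on $\overline D$, the other three are computed from
\begin{align*}
n\int k(z,w)\,d\sigma(w)&=nU^{T_*\sigma-\sigma}(Tz)=-g(z)/\beta+\mathrm{const}+O_{C^p}(H^2/n),\\
n^2\iint k\,d\sigma\,d\sigma&=\beta^{-2}\int U^\nu d\nu+O(H^3/n)=-\frac{\cD(g)}{2\beta^2}+O(H^3/n),\\
n\int k(z,z)\,d\sigma&=\int V\cdot\nabla\psi\,d\sigma+O(H^2/n)=\frac{\cD(\psi,g)}{2\beta}+O(H^2/n).
\end{align*}
In the last line we integrated by parts along $\Gamma$, using $d\sigma=e^{-\psi}|dz|/(2\pi)$. This proves \eqref{ward}. The final assertion is the change of variables formula.
\end{proof}

\begin{lem}\label{Lem_harmonic}
There are $p_1$ and $p_2$ such that, under $\PP_n^D$,
\begin{equation}\label{apriori}
\PP\big([X]_{p_1}\le\log^3n\big)\to1,\qquad[X]_{p_2}\le CX(\sd)+O_P(1).
\end{equation}
If $g\in C^\infty(\overline D)$ is harmonic in $D$, then $X(g)$ converges in law to a Gaussian with mean $\mathsf M(g)$ and variance $\cD(g)/(2\beta)$.
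\end{lem}

\begin{proof}
Write $\|P\|=\max_\Gamma|P|$. Then $\|P\|\ge1$ and $W_a\le\|P\|^\beta$. Since $U^\sigma$ is Lipschitz, the Bernstein--Walsh and Cauchy inequalities give $|P'|\le Cn\|P\|$ on $\overline D$. Hence $\int_D|P|^\beta\ge cn^{-2}\|P\|^\beta$. Now \eqref{insert} yields
$$
Z_n\ge cn^{-3}Z_{n-1},\qquad\E\sum_je^{\beta G_j}\le Cn^3 .
$$
So with high probability, each Whitney square of $D$ contains $O(\log n)$ particles. There are $O(1/s)$ such squares of side $s$. Summing over dyadic $s\ge1/n$, we get $X(\sd)\le C\log^2n$.

Smear each particle uniformly on a circle of radius $1/n$, and let $\mathcal I\ge0$ be the logarithmic energy of the smeared version of $X$. By subharmonicity, $\sum_{j\ne k}\log|z_j-z_k|\le-\mathcal I+Cn\log n$. As $Z_n\ge e^{-Cn\log n}$, we have $\mathcal I\le Cn\log n$ with high probability. On this event $[X]_1^2\le C(1+\mathcal I)\le Cn\log n$.

We improve this bound in two steps. By Lemma~\ref{Lem_ward} for $\pm g$ and Jensen's inequality,
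$$
\E\big[|X(g)|\mathbf 1_{\{[X]_p\le R\}}\big]\le C(1+R^2/n)\qquad\text{for harmonic $g$ with }\|g\|_{C^{p'}}\le1 .
$$
Let $g_l$, $l\ge1$, be the harmonic extensions of the trigonometric basis of $\Gamma$, so that $\|g_l\|_{C^{p'}}\le Cl^{p'+1}$. A function of unit $C^{p'+3}$ norm differs from its harmonic extension by $O(\sd)$. Hence
$$
[X]_{p'+3}\le CX(\sd)+C\sum_ll^{-p'-3}|X(g_l)|,
$$
and on $\{[X]_p\le R\}$ the last sum has expectation $O(1+R^2/n)$. Taking $p=1$ and $R^2=Cn\log n$ gives the first part of \eqref{apriori}. Taking $p=p_1$ and $R=\log^3n$ then gives the second.

Finally, fix $g$, and apply Lemma~\ref{Lem_ward} with $p=p_1$ and $\mathcal G=\{[X]_{p_1}\le\log^4n\}$. For large $n$, the set $T\mathcal G$ contains $\{[X]_{p_1}\le\log^3n\}$. Therefore $\E[e^{-X(g)}\mathbf 1_{\mathcal G}]\to e^{-\mathsf M(g)+\cD(g)/(4\beta)}$. This holds for all real multiples of $g$, which proves the convergence in law.
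\end{proof}

\begin{lem}\label{Lem_tight}
The sequence $\mathcal R_n$ is bounded away from $0$ and $\infty$, and $[X]_{p_2}$ is tight under $\PP_n^D$.
\end{lem}

\begin{proof}
In the disc, tightness follows from \eqref{apriori} and \eqref{depth}. So $\mathcal R_n\ge c$ by \eqref{reduction}.

Let $\tau>0$ be small, and call $a\in D$ deep if $\sd(a)\ge n^{-\tau}$. We have $\log W_a=\beta X(f_a)$, where $f_a=\log|\cdot-a|+G(\cdot,a)$ is harmonic in $D$. For deep $a$, its $C^l$ norm is $O(n^{(l+1)\tau})$. The measure $\nu$ associated with $f_a$ is the harmonic measure from $a$ minus $\sigma$. Hence
$$
\cD(f_a)=-2f_a(a)\le2\tau\log n+C,\qquad|\mathsf M(f_a)|\le C\cD(f_a)^{1/2}.
$$
Apply Lemma~\ref{Lem_ward} to $g=-\beta f_a$, with $n-1$ particles. If $\tau$ is small, we get
$$
\E_{n-1}\big[W_a\mathbf 1_{\{[X]_{p_1}\le\log^4n\}}\big]\le Cn^{\beta\tau}.
$$
Let $\mathcal G=\{[X]_{p_1}\le\log^3n\}$, and take $\tau\le\varepsilon/(2\beta)$. By \eqref{insert} and \eqref{depth2},
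$$
\PP_n^D(\mathcal G\text{ and some particle is deep})\le Cn^{\beta\tau}\frac{Z_{n-1}(D)}{Z_n(D)}\le Cn^{-\varepsilon/2}\frac{\mathcal R_{n-1}}{\mathcal R_n}.
$$
On $\mathcal G$, the density of $\PP_n^D$ with respect to $\PP_n^\D$ is at most $e^{C\log^6n}$. So by \eqref{depth2}, for a suitable constant $C_0$,
$$
\PP_n^D\big(\mathcal G,\text{ no particle is deep, and }X(\sd)>C_0\big)\le e^{C\log^6n-cn^\tau}\to0 .
$$
Combining these bounds with \eqref{apriori}, for each $t>0$ there is $K$ such that, for large $n$,
\begin{equation}\label{tight}
\PP_n^D([X]_{p_2}>K)\le t+Cn^{-\varepsilon/2}\mathcal R_{n-1}/\mathcal R_n .
\end{equation}
On the other hand, $\mathcal R_n\PP_n^D([X]_{p_2}\le K)\le C_K$ by \eqref{reduction}. With $t=1/2$, this gives $\mathcal R_n\le C+Cn^{-\varepsilon/2}\mathcal R_{n-1}$. Thus $\mathcal R_n$ is bounded, and tightness follows from \eqref{tight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_clt}]
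By Lemma~\ref{Lem_tight}, the density $e^F/\mathcal R_n$ is tight under $\PP_n^D$. So Theorem~\ref{Thm_layer} also holds under $\PP_n^D$, for the points $\phi^{-1}(z_j)$. Write $(g-g^\Gamma)\circ\phi=(1-|z|)f$ on $\overline\D$, with $f$ continuous. The map $\phi$ is conformal on the unit circle, and a function harmonic in $D$ has zero flux. Therefore
$$
X(g-g^\Gamma)\longrightarrow\delta_\beta\int_0^{2\pi}f(e^{it})\,dt=-\delta_\beta\int_\Gamma\partial_{\mathrm n}g\,|dz|
$$
in probability. Lemma~\ref{Lem_harmonic} gives the limit of $X(g^\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_free}]
By Theorem~\ref{Thm_clt}, the finite dimensional distributions of $X$ under $\PP_n^\D$ converge to those of $X^0+X^1$. Here $X^1(f)=-\delta_\beta\int_0^{2\pi}\partial_rf(e^{it})\,dt$. The field $X^0$ depends only on boundary values, and $X^0(z^{-k})=\sqrt{2k/\beta}\,\xi_k$ for $k\ge1$, with independent standard complex Gaussians $\xi_k$.

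By Theorem~\ref{Thm_layer}, $\sum_j(1-|z_j|)^2\to0$ in probability. So we may replace $k$ in \eqref{reduction} by the smooth kernel $k_0$. This kernel can be approximated in $C^{2p_2}$ by finite sums of products, and $[X]_{p_2}$ is tight. Hence $F$ converges in law, jointly with $X$. On $|z|=|w|=1$, the kernel $k_0$ has the same derivatives as the real part of \eqref{grunsky}. That series has no zero Fourier mode in either variable, nor on the diagonal. So $X^1$ does not contribute, and the limit is
$$
F_\infty=-\re\sum_{k,l\ge1}\sqrt{kl}\,a_{kl}\,\xi_k\xi_l+\Big(2-\frac\beta2\Big)X^0(\log|\phi'|).
$$
By Lemma~\ref{Lem_tight}, $\E_n^\D[e^F\mathbf 1_{\{|F|>K\}}]=\mathcal R_n\PP_n^D(|F|>K)$ is uniformly small for large $K$. Thus $\mathcal R_n\to\E e^{F_\infty}$. Moreover, the law of $X^0+X^1$ tilted by $e^{F_\infty}$ is the limit law of $X$ under $\PP_n^D$.

For $0\le\lambda<1$ we have $\E e^{-\lambda\re\xi_1^2}=(1-\lambda^2)^{-1/2}$. By the Takagi factorisation of $B$, the quadratic part of $F_\infty$ therefore has exponential moment
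$$
\det(I-BB^*)^{-1/2}=e^{I^L/24}.
$$
After tilting by the quadratic part, $X^0$ is a centred Gaussian field. A further linear tilt does not change its covariance, so by Theorem~\ref{Thm_clt} the variance of $X^0(\log|\phi'|)$ is now $\cD(\psi)/(2\beta)$. We conclude that
$$
\log\E e^{F_\infty}=\frac{I^L}{24}+\frac12\Big(2-\frac\beta2\Big)^2\frac{I^F}{2\beta},
$$
which is \eqref{main}.
\end{proof}

\appendix

\section{Factorisation of the density}\label{App}

Here we prove Lemma~\ref{Lem_factor}. Constants may depend on $K$, but not on $m$. Put $\zeta_j=T_\eta\tilde\zeta_j$ for $j\in A$, and $\tilde\zeta_k=k+iy_k$ for $k\in E$. Regularity and \eqref{vbound} give $1/K\le\tilde x_j\le m-1/K$ for $j\in A$. They also give, for labels in $A\cup E$,
\begin{equation}\label{reg}
|\tilde x_j-j|\le Cd_j^\gamma,\qquad\tilde y_j\le Cd_j^{1-10\gamma},\qquad\sum_{d_j\le d}\tilde y_j\le Cd^{1+\gamma}.
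\end{equation}
In particular, $\sum_j(1+\tilde y_j)d_j^{-1-2\gamma}\le C$. We go through the factors of \eqref{cyl}, discarding terms that depend on only one of $\eta$ and $\tilde\zeta$.

\smallskip
\emph{Distant particles.} Consider one period of labels, and the potential of the particles with $m^3<|k|\le n/2$. The sum of $\cot(\pi k/n)$ over these labels vanishes. So on $|\zeta|\le2m$, the gradient of this potential is at most $C\sum_k(m+|u_k|+y_k)/k^2=O(m^{-2})$. Its total action on the interior is thus a function of $\eta$ plus $O(1)$. In the other factors involving the interior, we may replace $\frac n\pi\sin\frac{\pi\zeta}n$ by $\zeta$ and $\lambda_n$ by $\pi\beta$, because $n\ge n_0(K,m)$.

\smallskip
\emph{One-body terms.} Including the Jacobian, these are
$$
\sum_{j\in A}\Big(2\log(1+v'(\tilde x_j))-\pi\beta\tilde y_j(1+v'(\tilde x_j))\Big).
$$
Replacing $v'(\tilde x_j)$ by $\nabla v(j)$ costs $C\sum_j(1+\tilde y_j)d_j^{2\gamma-2}=O(1)$. The only mixed term left is $-\pi\beta\sum_j\tilde y_j\nabla v(j)$.

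\smallskip
For the pair terms, put
$$
\kappa(x,t)=\frac{v(x)-v(t)}{x-t},\qquad\varrho=d_x+|x-t|,\qquad\kappa_{jk}=\kappa(\tilde x_j,\tilde x_k),
$$
so that $x_j-x_k=(\tilde x_j-\tilde x_k)(1+\kappa_{jk})$. Consider separately the cases $|x-t|\le d_x/2$ and $|x-t|>d_x/2$. By \eqref{vbound}, for $0<x<m$ and $t$ away from the jumps of $v$,
\begin{equation}\label{kappa}
|\kappa|\le C\varrho^{\gamma-1},\qquad|\partial_x\kappa|\le Cd_x^{\gamma-1}\varrho^{-1},\qquad|\partial_t\partial_x\kappa|\le C(d_x^{\gamma-1}+d_t^{\gamma-1})\varrho^{-2}.
\end{equation}
Also $1+\kappa_{jk}\ge c$. For interior pairs this follows from $|v'|\le1/10$. For mixed pairs it follows from \eqref{kappa} and $|x_j-x_k|\ge1/K$.

\smallskip
\emph{Interior pairs.} Note that $v'(x)-\kappa=(x-t)\partial_x\kappa$. For $j,k\in A$, we therefore have $(\zeta_j-\zeta_k)/(1+\kappa_{jk})=\tilde\zeta_j-\tilde\zeta_k+iw$, where $w$ is real and
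$$
|w|\le\tilde y_j+\tilde y_k,\qquad|w|\le C\frac{|\tilde x_j-\tilde x_k|}\varrho\big(\tilde y_jd_j^{\gamma-1}+\tilde y_kd_k^{\gamma-1}\big).
$$
Now $|\partial_y\log|x+iy||\le\min(1/|x|,|y|/x^2)$. Hence $\log|\zeta_j-\zeta_k|$ equals $\log|\tilde\zeta_j-\tilde\zeta_k|+\log(1+\kappa_{jk})$, up to an error of at most
$$
\frac C\varrho\big(\tilde y_jd_j^{\gamma-1}+\tilde y_kd_k^{\gamma-1}\big)\min\Big(1,\frac{\varrho^{1-10\gamma}}{|\tilde x_j-\tilde x_k|}\Big).
$$
For fixed $j$, the sum over $k$ of $\varrho^{-1}$ times the minimum is $O(d_j^{-9\gamma})$. By symmetry, the total error is at most $C\sum_j\tilde y_jd_j^{-1-8\gamma}=O(1)$.

\smallskip
\emph{Mixed pairs.} For $j\in A$ and $k\in E$ we have $\varrho\asymp|j-k|$. With $f(t)=\frac12\log(1+t^2)$,
$$
\log|\zeta_j-\zeta_k|=\log|\tilde x_j-k|+\log(1+\kappa_{jk})+f\Big(\frac{y_j-y_k}{x_j-x_k}\Big).
$$
Put $a=\tilde y_j/(j-k)$ and $b=y_k/(j-k)$, so that $|a|+|b|\le C\varrho^{-10\gamma}$. The argument of $f$ is $a-b+O(|a|d_j^{\gamma-1}+|b|d_k^{\gamma-1})$. As $|f'(t)|\le|t|$, replacing it by $a-b$ costs at most $C\sum_{l\in A\cup E}\tilde y_ld_l^{-1-9\gamma}=O(1)$ in total. Next,
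$$
f(a-b)=f(a)+f(b)-ab+O\big(|ab|(a^2+b^2)\big).
$$
By \eqref{reg}, the remainders sum to at most $C\sum\tilde y_jy_k\varrho^{-2-20\gamma}=O(1)$. The terms $f(a)$ and $f(b)$ are discarded, and $-ab$ gives the dipole interaction in the lemma.

\smallskip
\emph{Horizontal terms.} It remains to show that $\mathcal H=\sum\log(1+\kappa_{jk})$, summed over interior and mixed pairs, is a function of $\eta$ plus $O(1)$. Move every $\tilde x_j$ linearly to $j$. The bounds above hold along this path, and
$$
\frac{\partial\mathcal H}{\partial\tilde x_j}=\sum_{k\ne j}\frac{\partial_x\kappa(\tilde x_j,\tilde x_k)}{1+\kappa_{jk}}.
$$
By \eqref{kappa}, dropping the denominators and adding the term $k=j$ costs $O(d_j^{2\gamma-2})$. Now replace the $k$th term by the integral over $|t-k|<1/2$. On this cell $v$ is smooth, and it is constant if $k\in E$. The cost is at most
$$
C\sum_kd_k^\gamma\big(d_j^{\gamma-1}+d_k^{\gamma-1}\big)\varrho^{-2}=O(d_j^{2\gamma-2}).
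$$
With $x=\tilde x_j$ and $R=m^3+1/2$, we are left with
$$
\int_{-R}^R\partial_x\kappa(x,t)\,dt=v'(x)\log\frac{R+x}{R-x}-\mathrm{p.v.}\!\int_{-R}^R\frac{v(x)-v(t)}{(x-t)^2}\,dt .
$$
The first term is $O(m^{-2})$, and so is the error made by extending the last integral to $\R$. The function $v-u$ is bounded and supported within $2L$ of $\{0,m\}$. So by \eqref{harm}, the integral over $\R$ is $O(d_x^{-2})$ for $d_x\ge4L$. For smaller $d_x$ it is $O(1)$, because $v$ is smooth on $(-\frac12,m+\frac12)$. Thus $\partial\mathcal H/\partial\tilde x_j=O(d_j^{2\gamma-2})$, and $\mathcal H$ changes by at most $C\sum_jd_j^{3\gamma-2}=O(1)$ along the path. Its final value depends only on $\eta$. This proves Lemma~\ref{Lem_factor}. \qed

\end{document}
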